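\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\eps}{\varepsilon}
\newcommand{\pos}{\mathrm{pos}}

\title{Integer Flow-Cut Gaps in Graphs of Bounded Treewidth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chekuri, Shepherd and Weibel proved that the integer flow-cut gap is at most $5$ in series-parallel graphs, the graphs of treewidth at most two. They conjectured that the right value is $2$, and that integer and fractional flow-cut gaps always agree up to a constant factor. We prove a rounding theorem for every treewidth. In a graph of treewidth $k$, a fractional multiflow with load $x(e)$ can be replaced by an integral one with load at most $(1+\eps)x(e)+O(k^{19}\eps^{-4})$. This has the following consequences.
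\begin{itemize}
\item On every class of bounded treewidth, the integer and fractional flow-cut gaps are within a constant factor. With a recent embedding theorem, this bounds the integer flow-cut gap of every such class.
\item In series-parallel graphs, the cut condition yields an integral routing with load at most $(2+\eps)u_e+O(\eps^{-4})$ on an edge of capacity $u_e$. The constant $2$ is best possible.
\item The integer flow-cut gap of $k$-outerplanar graphs is polynomial in $k$. The previous bound was exponential.
\end{itemize}
We do not improve the bound $5$ for series-parallel graphs with small capacities, and the planar case remains open.
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be an undirected \emph{supply graph} with integer capacities $u_e\ge1$. Let $H$ be a \emph{demand graph} on $V$, each edge of which is a unit demand. Parallel edges are allowed. A \emph{fractional routing} gives each demand a probability distribution on the paths joining its ends. Its \emph{load} $x(e)$ is the expected number of demands that use $e$, and its \emph{congestion} is the least $\alpha\ge1$ with $x\le\alpha u$. The routing is \emph{integral} if each demand uses a single path.

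The \emph{cut condition} asks that no cut be crossed by more demand than capacity. For an instance that satisfies it, the \emph{flow-cut gap} is the least congestion of a fractional routing, and the \emph{integer flow-cut gap} is the least congestion of an integral one. The gap of a class of graphs is the supremum over its instances.

The flow-cut gap of a class equals the worst distortion needed to embed its shortest-path metrics into $\ell_1$ \cite{LLR,AR,GNRS}. For series-parallel graphs it is exactly $2$ \cite{CJLV,LR}. Gupta, Newman, Rabinovich and Sinclair \cite{GNRS} conjectured that it is bounded on every proper minor-closed class. Two recent preprints establish this for bounded treewidth \cite{OAItw} and for planar graphs \cite{OAIpl}.

Embeddings do not produce integral routings, and much less is known about these. Chekuri, Shepherd and Weibel \cite{CSW} proved that the integer flow-cut gap of series-parallel graphs is at most $5$; their proof gives load at most $4u_e+1$. They also proved a bound of $2^{O(k)}$ for $k$-outerplanar graphs. They conjectured that $5$ can be replaced by $2$. Their \emph{Gap-Conjecture} asks whether the integer gap is always within a constant factor of the fractional gap, and they note that this is open even if the constant may depend on the class of supply graphs.

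In general graphs, randomized rounding loses a factor $O(\log n/\log\log n)$ \cite{RT}, and an unbounded loss is unavoidable \cite{ACGKTZ}. In series-parallel graphs, Alem\'an Espinosa, Kumar, Poremba and Shepherd \cite{AKPS} round a feasible flow with demands of size at most $d_{\max}$ to an unsplittable one with load at most $2u_e+7.2\,d_{\max}$. For outerplanar graphs the bound is $u_e+2d_{\max}$ \cite{AS}. For bounded treewidth, constant factors are known when only a fraction of the demands must be routed \cite{CNS,EMPR}. We know of no earlier constant bound for routing all the demands in graphs of treewidth three.

\begin{theorem}\label{thm:main}
Let $G$ have treewidth at most $k$, where $k\ge1$, and let $0<\eps\le1$. If $H$ has a fractional routing in $G$ with load $x$, then it has an integral routing whose load on every edge $e$ is at most
\[
(1+\eps)\,x(e)+O(k^{19}\eps^{-4}).
\]
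\end{theorem}

The implied constant is absolute, and we have not tried to optimize the exponents. By \cite{ACGKTZ}, the additive term must grow with $k$. The proof uses no embedding theorem. The consequences for flow-cut gaps, and a version for unsplittable flows, are derived in Section~\ref{sec:congestion}.

\medskip\noindent{\bf Overview of results and techniques:}
We first add to $G$ a family of cliques whose edges can themselves be routed in $G$ with bounded load. A bounded rounding error on a new edge is then harmless. One would like the cliques to be the bags of a tree decomposition of bounded width, but this fails already for a long cycle. We therefore decompose $G$ into nested regions, each organized around a path-like \emph{strip} of cliques, and allow the boundary of a region to be far from its strip (Section~\ref{sec:structure}). This step builds on a decomposition of Boja\'nczyk and Pilipczuk \cite{BP}, which Geniet and Giocanti \cite{GG} recently used to bound the basis number of a graph.

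Demands parallel to edges of the enlarged graph can be rounded with purely additive error, by one sweep up and one sweep down the decomposition (Section~\ref{sec:parallel}).

The main work is to push arbitrary demands onto such edges (Section~\ref{sec:push}). A long demand affects too many constraints for iterated rounding to apply. We cut it at a few \emph{checkpoints}, round the pieces separately, and use the new cliques to repair the mismatches. The checkpoints are spread so that no clique is used too often. Some repairs need a route from a strip to the distant boundary of its region. For these we borrow a small fraction of the flow that already goes there.

\section{Basics and Notation}

We assume that $G$ is connected. Routings may use walks, since a walk can be shortened to a path. A flow of value $w$ between two vertices is a weighting of the paths between them with total weight $w$. For $D\subseteq V$, let $\partial D$ be the set of vertices outside $D$ that have a neighbour in $D$ in $G$. We use two standard properties of path decompositions: every clique lies in a bag, and a connected subgraph that meets two bags meets all the bags between them.

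\subsection{Three Rounding Lemmas}

The first lemma is the integrality of single-commodity flows.

\begin{lemma}\label{lem:sink}
If all demands share an end and have a fractional routing with load $y$, then they have an integral routing with load at most $\lceil y(e)\rceil$ on each edge $e$.
\end{lemma}

The second is due to Karp et al.\ \cite{KLRTVV}, by the method of Beck and Fiala \cite{BF}.

\begin{lemma}\label{lem:karp}
Suppose each of finitely many items has a probability distribution on a finite set of options. Each option $o$ carries a nonnegative vector $v_o$ whose coordinates sum to at most $1$. Then one can choose an option for each item so that, in every coordinate, the sum of the chosen vectors exceeds its expectation by at most $1$.
\end{lemma}

\begin{proof}
We modify the probabilities $p_o$. Let $F$ be the set of options with $0<p_o<1$, and let $I$ be the set of their items. Permanently drop a coordinate $r$ once $\sum_{o\in F}v_o(r)(1-p_o)\le1$; it can afterwards increase by at most $1$. Since $\sum_{o\in F}(1-p_o)=|F|-|I|$, fewer than $|F|-|I|$ coordinates remain as long as $F\neq\emptyset$. So some nonzero perturbation on $F$ preserves the remaining coordinates and the total probability of each item. Follow it until $F$ shrinks, and repeat.
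\end{proof}

The third applies the standard grouping of vertices along a spanning tree.

\begin{lemma}\label{lem:bucket}
Let $W$ be a connected graph, let $p\in V(W)$, and let $N>0$. Suppose a flow with load $y$ sends $w(v)$ units from each vertex $v$ to $p$. Then $V(W)$ has a partition into \emph{buckets} with the following property. If $\theta\ge1$ and nonnegative integers $n(v)$ satisfy
\[
n(U)\le\theta\max\{w(U),N\}\quad\text{for every bucket }U,
\]
then $n(v)$ paths can be routed from each $v$ to $p$ with load at most $\theta y+3\theta N+1$.
\end{lemma}

\begin{proof}
Each vertex of weight at least $N$ is a bucket by itself. Root a spanning tree. While the unassigned vertices weigh at least $N$, take a deepest vertex $v$ whose subtree has unassigned weight at least $N$. Collect the unassigned vertices of $\{v\}$ and of the subtrees of its children, one set at a time, until their weight reaches $N$. Make them a bucket and delete the child subtrees used. The buckets so formed have weight in $[N,2N)$ and are spanned by edge-disjoint trees. The remaining vertices form a last bucket, of weight less than $N$.

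Send the at most $\theta N$ units of the last bucket to $p$ along the original spanning tree. In each other non-singleton bucket, redistribute the at most $2\theta N$ units along its tree in proportion to $w$. Every vertex $v$ now holds at most $\theta w(v)$ units, which can follow the given flow. Apply Lemma~\ref{lem:sink}.
\end{proof}

\subsection{Strip Decompositions}

A \emph{strip decomposition} of $G$ of \emph{order} $a$ is a rooted tree of vertex sets, called \emph{regions}, with root $V$. Each region $D$ induces a connected subgraph and has $|\partial D|\le a$. It comes with a \emph{strip} $K_1,\dots,K_m$ of nonempty subsets of $D$, each of size at most $a$, whose union we call $Z_D$. We require the following.
\begin{itemize}
\item[(S1)] The strip is a path decomposition of $G[Z_D]$, and consecutive sets intersect.
\item[(S2)] The children of $D$ are the components of $G[D\setminus Z_D]$. Each child $C$ has a \emph{position} $\pos(C)$ such that $\partial C\subseteq K_{\pos(C)}\cup\partial D$.
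\end{itemize}
The graph $G^+$ is obtained from $G$ by adding, for every region $D$, a clique on $\partial D$ and a clique on each set of its strip. Each clique receives its own \emph{new edges}, so parallel edges may arise. The decomposition has \emph{cost} $\rho$ if the new edges, viewed as demands, have an integral routing in $G$ with load at most $\rho$.

\begin{fact}\label{fact:home}
\begin{enumerate}
\item[(a)] Each edge of $G^+$ has a unique \emph{home}: a region $D$ such that one end lies in $Z_D$ and the other in $Z_D\cup\partial D$. The home of a new edge on $\partial C$ is a proper ancestor of $C$.
\item[(b)] An edge of $G^+$ with exactly one end in a region $D$ has its other end in $\partial D$.
\item[(c)] The ends of a new edge with home $D$ lie together in a set of the strip of $D$ or in the boundary of a child of $D$. Hence the strip is a path decomposition of $G^+[Z_D]$.
\item[(d)] The boundary of a child $C$ meets $K_{\pos(C)}$.
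\end{enumerate}
\end{fact}

\begin{proof}
The sets $Z_D$ partition $V$. By (S2), $\partial C$ is covered by the sets $Z_D$ of the proper ancestors $D$ of $C$. Statements (a) and (c) are now clear except for a new edge $vv'$ on some $\partial C$. Say $v\in Z_D$ and $v'\in Z_{D'}$, where $C\subsetneq D\subseteq D'$. Both ends have neighbours in $C$, so both lie in the boundary of the child of $D$ that contains $C$. This proves (a) and (c), and (b) follows from (a). Statement (d) holds because $G[D]$ is connected.
\end{proof}

\section{Constructing a Strip Decomposition}\label{sec:structure}

\begin{theorem}\label{thm:structure}
A connected graph of treewidth at most $k$ has a strip decomposition of order $O(k^2)$ and cost $O(k^9)$.
\end{theorem}

We need two lemmas. The first reduces treewidth to pathwidth. It is a version of \cite[Lemma 5.9]{BP}; see also \cite[Section 5]{GG}. We include a proof, whose idea of splitting requests between two paths is from \cite{BP}.

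\begin{lemma}\label{lem:bp}
Let $G$ be connected, of treewidth at most $k$. There is a rooted tree of connected vertex sets, with root $V$, in which each set $D$ has $|\partial D|\le k$ and a nonempty \emph{core} $Z\subseteq D$. The children of $D$ are the components of $G[D\setminus Z]$. Moreover:
\begin{enumerate}
\item[(a)] Let $F$ be obtained from $G[Z]$ by making $\partial C\cap Z$ a clique for each child $C$. Then $F$ has a path decomposition with bags of size at most $4k+4$.
\item[(b)] The demands consisting of all pairs in $\partial D$, for all sets $D$, have an integral routing in $G$ with load $O(k^4)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take an elimination order of width at most $k$. Let $D_w$ be the component containing $w$ in the subgraph induced by $w$ and the vertices before it. Inclusion among the sets $D_w$ defines a rooted tree on $V$, the elimination tree. The set $\partial D_w$ consists of at most $k$ ancestors of $w$, and the bags $\beta(w)=\{w\}\cup\partial D_w$ form a tree decomposition. Our sets will be among the $D_w$.

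Put $q=\binom k2$ and $R=q(2q+1)$. We work from the root down. A set $D=D_r$ has at most $R$ \emph{requests}. Each is a pair in $\partial D$ that must be joined by a path with nonempty interior in $D$. Every pair in $\partial D$ is requested once on behalf of $D$, and the other requests are inherited. If $|\partial D|\le1$, there are none and we take $Z=\{r\}$.

Otherwise let $st$ be the most frequent request. Let $Z$ be the set of $w\in D$ such that $D_w$ meets every $s$--$t$ path with nonempty interior in $D$. This set contains $r$ and is closed under taking ancestors within $D$. The components of $G[D\setminus Z]$ are the sets $D_c$ where $c\notin Z$ and the parent of $c$ is in $Z$.

Contract each of these components. No single contracted vertex meets all the $s$--$t$ paths under consideration. By Menger's theorem, two such paths, possibly equal, have no contracted vertex in common. Divide the $st$ requests evenly between them, and route the other requests arbitrarily in the contracted graph. Each passage through a contracted vertex becomes a request of that child. If $D$ has $n\le R$ requests, then a child inherits at most $n-n/(2q)+1/2\le R-q$. So it has at most $R$ requests after its own are added. An edge of $G$ is used directly at only one set $D$, and there at most $R$ times. This proves (b).

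For (a), let $\ell_1,\dots,\ell_\tau$ be the lowest elements of $Z$. The sets $D_{\ell_i}$ are connected, disjoint and pairwise nonadjacent. Contracting them turns each into a cut vertex between $s$ and $t$, and we number them in order from $s$. Let $Y$ be a component of $G[D\setminus\bigcup_iD_{\ell_i}]$. It is adjacent to one set $D_{\ell_i}$ or to two consecutive ones, since otherwise it would bypass a cut vertex.

If $w\in Y\cap Z$, then $D_w$ is connected and contains some $D_{\ell_i}$. Following a path in $D_w$ from $w$ to the first such set shows that $w$ is an ancestor of an $\ell_i$ for which $D_{\ell_i}$ is adjacent to $Y$. Thus $Y\cap Z$ lies on two root paths of the elimination tree. Every edge of $F$ joins some $w$ to a vertex of $\partial D_w$. Uniting the bags $\beta(w)$ of equal depth on the two paths, and restricting to $Y\cap Z$, therefore gives a path decomposition of $F[Y\cap Z]$ with bags of size at most $2k+2$.

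Let $X_i=\beta(\ell_i)\cap Z$ and $X_{\tau+1}=\emptyset$. Every edge of $F$ lies within some $Y$ or some $X_i$. For $i=1,\dots,\tau$, list the bag $X_i\cup X_{i+1}$. Follow it by the decompositions of those $Y$ whose first adjacent set is $D_{\ell_i}$, with $X_i\cup X_{i+1}$ added to every bag. A vertex of such a $Y$ belongs to no $X_j$ with $j\notin\{i,i+1\}$, so the result is a path decomposition of $F$.
\end{proof}

The second lemma lowers pathwidth by removing a strip. It plays the part that Simon's factorization theorem plays in \cite{BP}.

\begin{lemma}\label{lem:strip}
Let $F$ be a connected graph with a path decomposition whose bags have size at most $q$. There are nonempty sets $K_1,\dots,K_m$ of size at most $2q$, with union $Z$, such that:
\begin{enumerate}
\item[(a)] They form a path decomposition of $F[Z]$, and consecutive sets intersect.
\item[(b)] Each component of $F-Z$ has its neighbours in a single $K_r$, and has a path decomposition with bags of size at most $q-1$.
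\item[(c)] Each $K_r$ lies in a connected subgraph $F_r$ of $F$, and every edge is in at most four of the $F_r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let the bags be $B_1,\dots,B_n$. We may assume that they are nonempty, that $n\ge2$ and that $|B_n|=1$. Assign each edge to one bag containing its ends. For $i<j$, let $F[i,j]$ have vertex set $B_i\cup\dots\cup B_j$ and the edges assigned to these bags. A component of $F[i,j]$ is \emph{crossing} if it meets both $B_i$ and $B_j$. By taking a minimal subpath, one sees the following.
\begin{itemize}
\item[($*$)] Every path of $F$ from $B_1\cup\dots\cup B_i$ to $B_j\cup\dots\cup B_n$ contains a path of $F[i,j]$ from $B_i$ to $B_j$.
\end{itemize}
In particular a crossing component exists, and it is unique if $j=n$. Put $i_0=1$. Let $i_r$ be the least $j>i_{r-1}$ for which $F[i_{r-1},j]$ has a unique crossing component, and stop when $i_m=n$. Set $K_r=B_{i_{r-1}}\cup B_{i_r}$. Then (a) holds.

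A component $Y$ of $F-Z$ occurs only in bags strictly between some $i_{r-1}$ and $i_r$, so its neighbours lie in $K_r$. It is connected in $F[i_{r-1},i_r-1]$, which has at least two crossing components. One of these avoids $Y$ and meets every bag in that range. This proves (b).

For (c), let $\lambda=i_{\max\{r-2,0\}}$ and $\mu=i_{\min\{r+1,m\}}$, and let $F_r$ be a crossing component of $F[\lambda,\mu]$. By ($*$), it contains the unique crossing component of each $F[i_{j-1},i_j]$ in this range. Suppose that another component $X$ of $F[\lambda,\mu]$ meets $K_r$. Since $F$ is connected, $X$ is incident with an edge assigned outside $[\lambda,\mu]$, say to the left. Then $\lambda=i_{r-2}$ and $X$ meets $B_\lambda$. By ($*$), $X$ meets the crossing component of $F[i_{r-2},i_{r-1}]$, a contradiction. The other side is symmetric. Finally, every index lies in at most four of the intervals $[\lambda,\mu]$.
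\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Take a set $D$ from Lemma~\ref{lem:bp}, with core $Z$ and graph $F$. Note that $F$ is connected. For $Y\subseteq Z$ connected in $F$, let $\widehat Y$ be the union of $Y$ and the children of $D$ adjacent to it. This set is connected in $G$, and $\widehat Z=D$.

Start with $Y=Z$. Make $\widehat Y$ a region, with the strip that Lemma~\ref{lem:strip} gives for $F[Y]$, and recurse on the components $Y'$ left after deleting the strip from $F[Y]$. The children of $\widehat Y$ are the sets $\widehat{Y'}$, together with those children $C$ of $D$ inside $\widehat Y$ for which $\partial C\cap Y$ lies in the union of the strip. In the second case $\partial C\cap Y$ is a clique of $F$, so it lies in one set of the strip. Hence (S1) and (S2) hold. The recursion ends after $4k+4$ rounds, and each round adds at most $8k+8$ vertices to a boundary. Doing this for every $D$ gives a strip decomposition of order $a=O(k^2)$.

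To bound the cost, form a graph on $Z\cup\partial D$ from the edges of $G$ there and a clique on $\partial C$ for each child $C$ of $D$. In this graph, any two vertices of $\partial\widehat Y$ are joined by a path with nonempty interior in $Y$. Any two vertices of a strip set $K_r$ are joined within $F_r$. The sets $Y$ of one round are disjoint and nonadjacent, so these paths have load $O(a^2)$ per round and $O(ka^2)$ in all. Replacing the clique edges by the paths of Lemma~\ref{lem:bp}(b) gives load $O(k^5a^2)=O(k^9)$ in $G$.
\end{proof}

\section{Demands Parallel to Edges}\label{sec:parallel}

In this section and the next, $G$ has a fixed strip decomposition of order $a\ge1$.

\begin{theorem}\label{thm:parallel}
Suppose each demand is attached to an edge of $G^+$ with the same ends, and the demands have a fractional routing in $G$ with load $y$. Put $y=0$ on new edges. Then the demands have an integral routing in $G^+$ with load at most $y+a^2+4a+1$.
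\end{theorem}

We organize the edges of $G$ into \emph{boxes}. A box has at most $a$ \emph{terminals}, which span a new clique, and a list of edge-disjoint \emph{parts}. A part is an edge of $G$ or another box. Each region $D$, with strip $K_1,\dots,K_m$, defines the following boxes.

The box $[D]$ has terminals $\partial D$. Its parts are the boxes $[C]$ of the children of $D$ and the edges of $G$ with home $D$. So its edges are those with an end in $D$. A path on these edges is \emph{admissible} if one end is in $\partial D$ and the other is in $Z_D\cup\partial D$.

Give each edge of $G[Z_D]$ a position $i$ such that $K_i$ contains its ends. \emph{Slot} $i$ consists of the edges at position $i$ and the boxes $[C]$ of the children at position $i$. There are three boxes with terminals $K_i$, whose parts are
\[
L_i:\ \text{slot }i,\ L_{i-1};\qquad
R_i:\ \text{slot }i,\ R_{i+1};\qquad
M_i:\ \text{slot }i,\ L_{i-1},\ R_{i+1}.
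\]
Here $L_0$ and $R_{m+1}$ are omitted. A path on the edges of one of these boxes is \emph{admissible} if it avoids $\partial D$ and has both ends in $K_i$.

\begin{lemma}\label{lem:box}
Cut an admissible path of a box into maximal subpaths that each use a single part. If such a part is a box, then the subpath is admissible for it and joins two of its terminals.
\end{lemma}

\begin{proof}
An end $v$ of the subpath is an end of the whole path or is incident with two parts. So it lies in no child of $D$. If the part is $[C]$, this gives $v\in\partial C$. If the part is $L_{i-1}$, then $v\in Z_D$, and $v$ lies in sets $K_l$ and $K_{l'}$ with $l\le i-1<l'$. Hence $v\in K_{i-1}$. The case of $R_{i+1}$ is symmetric.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:parallel}]
Throughout, every unrouted demand keeps a unit flow in $G$. These flows are only regrouped, cut into subpaths or reduced, so their total load never increases.

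\emph{Upward sweep.} Process the regions from the leaves to the root. At $D$, consider each edge $e=vv'$ with home $D$, and pool the flows of the demands attached to it. Classify the paths by their first and last vertices $p,p'$ in $\partial D$, with one more class for paths that avoid $\partial D$. Round the value of each class down to an integer, and assign that many demands to it. At most $a^2+1$ demands are left over, and we route them on $e$.

If a class avoids $\partial D$, then $v$ and $v'$ lie in a common $K_i$, and its paths are admissible for $M_i$. Give its demands to $M_i$. Replace each demand of class $(p,p')$ by the demands $vp$, $pp'$ and $p'v'$, omitting trivial ones. The first and last have admissible flows for $[D]$, and we give them to $[D]$. Attach $pp'$ to the corresponding new edge on $\partial D$. By Fact~\ref{fact:home}(a), that edge is processed later.

\emph{Downward sweep.} All unrouted demands now belong to boxes. Process the boxes so that each precedes its parts. For the current box, form an auxiliary graph. It contains each part that is an edge and, for each part that is a box, a separate edge for every pair of terminals of that part. By Lemma~\ref{lem:box}, the flows induce a fractional routing in this graph, with load $w$ say. Every demand has an end at one of the at most $a$ terminals of the current box. Applying Lemma~\ref{lem:sink} once per terminal gives an integral routing with load at most $w+a$.

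Suppose an auxiliary edge $g$ represents two terminals of a part. Route up to $a$ of the paths that use $g$ on the new edge between these terminals. At most $w(g)$ remain. They become demands of that part, with flow taken from the corresponding subpaths.

An edge of $G$ is a part of at most four boxes, so this sweep loads it by at most $y+4a$. A box $[C]$ is a part of at most four boxes, and $L_i$ and $R_i$ are parts of at most two each. So this sweep uses each new edge at most $4a$ times.
\end{proof}

\section{Pushing Arbitrary Demands onto Edges}\label{sec:push}

\begin{theorem}\label{thm:push}
Let $0<\eta\le1/16$, and let $H$ have a fractional routing in $G$ with load $x$. There is a nonnegative vector $z$ on the edges of $G^+$ such that:
\begin{enumerate}
\item[(a)] $G$ carries a flow of value $z(e)$ between the ends of each edge $e$ of $G^+$, with total load at most $x/(1-\eta)$.
\item[(b)] $H$ has an integral routing in $G^+$ with load at most $(1+18\eta)z+O(a^5\eta^{-4})$.
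\end{enumerate}
\end{theorem}

The proof occupies this section. Put
\[
N=\eta^{-2},\qquad h=10a^3\eta^{-2},\qquad B=10a^4\eta^{-4}.
\]

\subsection{Induced Paths and Types}

Shorten each path $P$ of the fractional routing as follows. Starting at its first vertex, repeatedly \emph{hop} to the last vertex of $P$ that is adjacent in $G^+$ to the current one. The result is an induced path of $G^+$, and its hops stand for edge-disjoint subpaths of $P$. From now on each demand has a random induced path.

An induced path cannot leave a clique and return to it. By Fact~\ref{fact:home}, this has two consequences for a region $D$.
\begin{itemize}
\item[(I1)] A subpath with both ends in $Z_D\cup\partial D$ stays in $Z_D\cup\partial D$.
\item[(I2)] If a subpath lies in $Z_D$ and has both ends in $K_l\cup\dots\cup K_{l'}$, then each of its hops lies within one of $K_l,\dots,K_{l'}$.
\end{itemize}

Consider a demand $st$, and let $D$ be the smallest region containing both ends. If $s$ lies in a child $C$ of $D$, put $S=\partial C$ and give $s$ the position $\pos(C)$. If $s\in Z_D$, put $S=\{s\}$ and give $s$ a position $i$ with $s\in K_i$. Define $T$ and the position of $t$ in the same way. Name the ends so that their positions satisfy $i\le j$.

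The \emph{centre} of a path runs from its first vertex in $S$ to its last vertex in $T$. These occur in that order, because $s$ and $t$ do not lie in a common child. By (I1), the centre lies in $Z_D\cup\partial D$. Call the path \emph{outer} if its centre meets $\partial D$, and call the first such vertex its \emph{exit}. Otherwise call it \emph{inner}. The centre of an inner path starts in $K_i$ and ends in $K_j$.

If the path is outer with probability less than $\eta$, condition on its being inner and give the demand \emph{type} $(D,0)$. This raises loads by a factor of at most $1/(1-\eta)$. Otherwise some $p\in\partial D$ is the exit with probability at least $\eta/a$. Fix such a $p$ and give the demand type $(D,p)$.

For each type we \emph{mark} some indices of the strip of $D$. For type $(D,0)$, mark all of them. For type $(D,p)$, scan from left to right. Mark $l$ as soon as at least $B$ ends of demands of this type have positions after the previous mark and at most $l$. A demand is \emph{short} if no index in $[i,j]$ is marked for its type.

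\subsection{Gates, Moves and Buckets}

The demand $st$ has the following sequence of \emph{gates}:
\begin{enumerate}
\item the set $\{s\}$, then the sets $\partial C$ for the regions $C$ with $s\in C\subsetneq D$, from the smallest region to the largest;
\item the \emph{central} gates $K_l$ for the marked $l\in[i,j]$, from left to right;
\item the sets $\partial C$ for the regions $C$ with $t\in C\subsetneq D$, from the largest region to the smallest, then the set $\{t\}$.
\end{enumerate}
The first group ends with $S$, and the third begins with $T$. A gate $\partial C$ is identified by its region $C$, and a central gate by its type and index.

Each path has a \emph{state} at each gate. In the first group this is its first vertex in the gate, and in the third group its last. At a central gate $K_l$, the state of an inner path is the first vertex of its centre in $K_l$. The state of an outer path at every central gate is its exit. The states occur along the path in the order of the gates.

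A \emph{step} is a pair of consecutive gates. The subpath between the two states of a step is a \emph{move}, provided it has at least one hop. As an exception, the step from $S$ to $T$ of a short demand has no move.

The \emph{base} of a step is its later gate if that gate is in the third group, and its earlier gate otherwise. The state at the base is the \emph{source} of the move, and the other state is its \emph{sink}. The source always belongs to the base, because an outer path has no move between two central gates.

We next define connected subgraphs of $G^+$, called \emph{zones}, that contain the moves.
\begin{itemize}
\item The \emph{large zone} $W_D$ of a region $D$ consists of the edges of $G$ with home $D$ and the new cliques on $\partial D$, on the sets of its strip, and on the boundaries of its children. By Fact~\ref{fact:home}, it is connected, and vertices of $Z_D\cup\partial D$ that are adjacent in $G^+$ are adjacent in $W_D$.
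\item For each type, the marks $l_1<\dots<l_r$ define intervals $[1,l_1],[l_1,l_2],\dots,[l_r,m]$. The \emph{small zone} of an interval $[l,l']$ is the union of the new cliques on $K_l,\dots,K_{l'}$.
\end{itemize}
By (I1), a move within the first or third group, with sink at the gate $\partial C$, lies in $W_C$. A move in the centre of an outer path lies in $W_D$ and has its sink in $\partial D$. By (I2), a move in the centre of an inner path lies in a small zone $[l,l']$ of its type and has its sink in $K_l\cup K_{l'}$.

Assign each hop of a move to an edge of that zone. Assign each hop in the centre of a short demand to an edge of $W_D$. Let $z(e)$ be the expected number of hops assigned to $e$. The subpaths that the hops stand for give part (a) of Theorem~\ref{thm:push}.

A \emph{system} is a zone together with a sink. A large zone has at most $a$ sinks and a small zone at most $2a$. An edge lies in at most two large zones and at most $2(a+1)$ small zones, hence in $O(a^2)$ systems.

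In each system, let $w(v)$ be the expected number of moves with source $v$. Form buckets by Lemma~\ref{lem:bucket}, and put
\[
\sigma(U)=\eta\max\{w(U),N\}
\]
for each bucket $U$. A move belongs to the bucket of its system that contains its source. Its \emph{length} is $1/\sigma(U)$, which is at most $\eta$. The moves of one bucket have total expected length at most $1/\eta$.

\subsection{Checkpoints}

\begin{lemma}\label{lem:check}
We can select some gates of each demand as \emph{checkpoints} so that the following hold. The checkpoints cut each gate sequence into \emph{pieces} whose moves have total expected length less than $4\eta$. Every gate $\partial C$ and every central gate is a checkpoint for at most $h$ demands.
\end{lemma}

\begin{proof}
The moves of steps based at $\partial C$ lie in the large zone of the parent of $C$, or in a small zone of the parent whose interval contains $\pos(C)$. These zones give at most $a+4a(a+1)\le9a^2$ systems. In each system, at most $a$ buckets meet $\partial C$. So the steps based at $\partial C$, over all demands, have total expected length at most $9a^3/\eta$. The same bound holds for a central gate, which is the base of steps in only one small zone.

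Divide the steps of each demand into consecutive \emph{windows}, closing a window as soon as its expected length reaches $\eta$. Closed windows have expected length in $[\eta,2\eta)$, and the remainder has expected length less than $\eta$. In each closed window, choose a step with probability proportional to its expected length, and make its base a checkpoint. A gate $\partial C$ or a central gate is chosen at most $9a^3/\eta^2$ times in expectation.

Apply Lemma~\ref{lem:karp}, with the closed windows as items and these gates as coordinates. It gives a choice in which each is chosen at most $9a^3/\eta^2+1\le h$ times. Every piece lies within two consecutive windows, where the remainder counts as a window.
\end{proof}

We make one adjustment for a demand of type $(D,p)$, $p\in\partial D$, that has a central checkpoint. Delete the pieces between its first and last central checkpoints. Merge the piece that ends at the first with the piece that begins at the last. Every piece now has expected length less than $8\eta$.

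\subsection{Rounding and Repairing}

\begin{proof}[Proof of Theorem~\ref{thm:push}(b)]
For each piece separately, we choose one path of its demand and keep only the states and moves of that path on the piece. First condition on these moves having total length at most $1$. By Markov's inequality, this event has probability at least $1-8\eta$.

Apply Lemma~\ref{lem:karp} with the pieces as items and the buckets as coordinates. The coordinate $U$ of an option is its number of moves in $U$, divided by $\sigma(U)$. The number of chosen moves in $U$ is then at most
\[
\frac{w(U)}{1-8\eta}+\sigma(U)\le\theta\max\{w(U),N\},\qquad\text{where }\theta=1+17\eta.
\]
By Lemma~\ref{lem:bucket}, applied in each system, we can join the source of every chosen move to its sink with total load at most
\begin{equation}\label{eq:moves}
\theta z+O(a^2\eta^{-2}).
\end{equation}

Three kinds of gaps must be closed to obtain a walk for each demand. For an interval $J$ of indices in the strip of $D$, let $\Lambda_J$ be the union of the new cliques on $K_l$, for $l\in J$, and on $\partial C$, for the children $C$ with $\pos(C)\in J$. It is connected by (S1) and Fact~\ref{fact:home}(d). Disjoint intervals give edge-disjoint graphs.

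\emph{Checkpoints.} At a checkpoint $\partial C$, or a central checkpoint of type $(D,0)$, the two adjacent pieces may have different states. Both states lie in the gate, and we join them by a new edge of its clique. This adds at most $h$ to each load.

\emph{Short demands.} For a short demand we must join the states at $S$ and $T$. Both positions lie in one maximal interval $J$ of unmarked indices, and we use any path in $\Lambda_J$. For a given type, fewer than $B$ ends have positions in $J$. So this adds at most $aB$ to each load.

\emph{Merged pieces.} Consider a merged piece of type $(D,p)$. We must join its states at the first and last central checkpoints. If these checkpoints coincide, or if the chosen path is outer, the two states are equal. Otherwise they lie in their gates, and we connect each of them to $p$. For each marked $l$, this creates at most $h$ requests from vertices of $K_l$ to $p$.

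Let $J$ consist of the indices after the previous mark and up to $l$. At least $B$ ends of demands of type $(D,p)$ have positions in $J$. With probability at least $\eta/a$, the path of such a demand has exit $p$. In that event, the portion of its centre on the side of that end joins a vertex of $\Lambda_J$ to $p$. These portions form a flow of value at least $B\eta/a=h/\eta$ from $\Lambda_J$ to $p$.

Route the requests from $K_l$ fractionally, first through $\Lambda_J$ and then along this flow scaled by at most $\eta$. Each end of a demand serves at most one mark, and the two ends use disjoint sets of hops. So, over all types, the borrowed flows have load at most $\eta z$. The paths in the graphs $\Lambda_J$ add at most $h$ per type.

All requests of type $(D,p)$ have sink $p$ and are routed in $W_D$. Lemma~\ref{lem:sink} makes their routing integral, adding at most $1$ on the edges of $W_D$. An edge lies in at most two large zones, each with at most $a$ such types. So the merged pieces add at most $\eta z+2a(h+1)$ to the load.

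Adding the three repairs to \eqref{eq:moves} gives load at most $(1+18\eta)z+O(a^5\eta^{-4})$.
\end{proof}

\section{Integral Routing with Congestion}\label{sec:congestion}

\subsection{Graphs of Bounded Treewidth}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take a strip decomposition of order $a=O(k^2)$ and cost $\rho=O(k^9)$ from Theorem~\ref{thm:structure}. Apply Theorem~\ref{thm:push} with $\eta=\eps/21$.

On each edge $e$ of $G^+$, leave $O(a^5\eps^{-4})$ traversals in place, so that at most $(1+18\eta)z(e)$ others remain. View these others as demands attached to $e$. By Theorem~\ref{thm:push}(a), they have a fractional routing in $G$ with load at most
\[
\frac{1+18\eta}{1-\eta}\,x\le(1+\eps)x.
\]
Route them by Theorem~\ref{thm:parallel}. This gives an integral routing of $H$ in $G^+$. Its load is at most $(1+\eps)x+O(a^5\eps^{-4})$ on the edges of $G$, and $O(a^5\eps^{-4})$ on the new edges. Replacing each new edge by its path in $G$ adds $O(\rho a^5\eps^{-4})=O(k^{19}\eps^{-4})$.
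\end{proof}

\begin{corollary}\label{cor:gap}
Let $G$ have treewidth at most $k$ and all capacities at least $U\ge1$. If $H$ has a fractional routing with congestion $\alpha$, then for every $0<\eps\le1$ it has an integral routing with congestion
\[
(1+\eps)\alpha+O(k^{19}\eps^{-4}/U).
\]
In particular, the integer flow-cut gap of every instance on $G$ is $O(k^{19})$ times its flow-cut gap.
\end{corollary}

This proves the class-dependent form of the Gap-Conjecture for every class of bounded treewidth, and it does so instance by instance. These classes include all minor-closed classes that exclude a planar graph \cite{RS}.

The main theorem of the preprint \cite{OAItw} states that, for each fixed $k$, shortest-path metrics of graphs of treewidth at most $k$ embed into $L_1$ with bounded distortion. Hence their flow-cut gap is bounded, and Corollary~\ref{cor:gap} gives the following.

\begin{corollary}[using \cite{OAItw}]
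For every $k$, the integer flow-cut gap of graphs of treewidth at most $k$ is bounded.
\end{corollary}

\subsection{Series-Parallel and $k$-Outerplanar Graphs}

\begin{corollary}\label{cor:sp}
Let $G$ be series-parallel and let $G,H$ satisfy the cut condition. For every $0<\eps\le1$, there is an integral routing with load at most $(2+\eps)u_e+O(\eps^{-4})$. The integer flow-cut gap of the series-parallel instances with all capacities at least $U$ lies between $2$ and $2+O(U^{-1/5})$.
\end{corollary}

\begin{proof}
By \cite{CJLV}, there is a fractional routing with load at most $2u$. Apply Theorem~\ref{thm:main} with $\eps/2$, and take $\eps=U^{-1/5}$ for the second statement. There are series-parallel instances with flow-cut gap arbitrarily close to $2$ \cite{LR,CSW}. Multiplying their capacities and demands by a large integer does not change that gap, which gives the lower bound.
\end{proof}

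\begin{corollary}
The integer flow-cut gap of $k$-outerplanar graphs is $k^{O(1)}$.
\end{corollary}

\begin{proof}
These graphs have treewidth at most $3k-1$ \cite{Bod}. Their flow-cut gap is $k^{O(1)}$ by \cite{CCELV}, and indeed $O(1)$ by \cite{OAIpl}. Apply Corollary~\ref{cor:gap}.
\end{proof}

\subsection{Unsplittable Flows}

Now let the demands have arbitrary positive sizes, at most $d_{\max}$, and weight the loads by size.

\begin{corollary}
Let $0<\eps\le1$. In a graph of treewidth at most $k$, a fractional routing with load $x$ can be replaced by one that sends each demand along a single path and has load at most $(1+\eps)x+O(k^{19}\eps^{-5})\,d_{\max}$.
\end{corollary}

\begin{proof}
Put $\delta=\eps/3$. For each $j\ge0$, take the demands with sizes in $\bigl(d_{\max}(1+\delta)^{-j-1},\,d_{\max}(1+\delta)^{-j}\bigr]$, and let $x_j$ be their load. Treat them as unit demands and apply Theorem~\ref{thm:main} with parameter $\delta$. The resulting weighted load is at most $(1+\delta)^2x_j+O(k^{19}\delta^{-4})\,d_{\max}(1+\delta)^{-j}$. Sum over $j$.
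\end{proof}

For series-parallel graphs, this replaces the factor $2$ of \cite{AKPS} by $1+\eps$, at the price of a larger additive term.

\subsection{What Remains Open}

Corollary~\ref{cor:sp} gives the value $2$ conjectured in \cite{CSW} only in the limit of large capacities. For unit capacities our additive term is far too large, and the bound $5$ still stands. We have also not settled whether the integer flow-cut gap of planar graphs is bounded. By \cite{OAIpl}, it would suffice to round fractional routings in planar graphs with constant loss. Our argument does not give this, because its additive term depends on the size of the separators.

\end{document}
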